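\documentclass[11pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\CT}{CT}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\y}{\mathbf y}
\newcommand{\cK}{\mathcal K}
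\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\T}{\mathsf T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Nmin}{N_{\min}}
\newcommand{\Nout}{N_{\mathrm{out}}}

\title[Optimal Unimodular Decomposition]
{Optimal Unimodular Decomposition and the Complexity of Lattice-Point Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a factor depending only on the dimension, how many
unimodular cones are needed to express the generating function of a rational
simplicial cone. For a shifted cone in dimension $d$ whose dual has index $D$,
our algorithm produces a signed sum of $O_d((1+\log D)^{d-1})$ unimodular
cone generating functions. The corresponding exponent is about $d\ln d$ for
Barvinok's algorithm and about $d^2\ln d$ for the recent algorithm of Xin and
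Zhang. The exponent $d-1$ is optimal. Moreover, on every input the number of
terms is within a factor $O_d(1)$ of the minimum over all representations with
at most $d$ binomials in each denominator. A recursive version counts the
lattice points of a simplex with $L$-bit data in $O(L^{d-1+\varepsilon})$ bit
operations. We also show that denumerants are $\#\mathrm W[1]$-hard with
respect to the number of parts, and that lowering the exponent $d-1$ in the
running time for any one $d\ge3$ would give a saving over exhaustive search for
Max-$k$-SAT that is exponential and independent of $k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$. For a rational polyhedron $\cP\subseteq\RR^d$ containing no line,
the series
\[
 \sigma_{\cP}(\y):=\sum_{x\in\cP\cap\ZZ^d}\y^x,
 \qquad \y^x:=y_1^{x_1}\cdots y_d^{x_d},
\]
represents a rational function. If $\cP$ is bounded, then
$\sigma_\cP(\mathbf 1)$ is its number of lattice points. A classical example
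is Sylvester's \emph{denumerant with $d+1$ parts}: the number of nonnegative
integer solutions of $a_0x_0+\dots+a_dx_d=b$, where the $a_i$ are positive
integers. It counts the lattice points of a $d$-dimensional simplex.

By Brion's theorem \cite{Brion}, the computation of $\sigma_\cP$ comes down to
shifted cones $\cK^v:=v+\cK$, where $v\in\QQ^d$ and $\cK$ is a
full-dimensional rational simplicial cone. The index $\ind(\cK)$ is the
absolute determinant of the primitive ray generators. We write $\cK^*$ for the
dual cone and put $D:=\ind(\cK^*)$. A \emph{representation of length $N$} is
an identity
\begin{equation}\label{eq:rep}
 \sigma_{\cK^v}(\y)=\sum_{i=1}^N
 \frac{\gamma_i\,\y^{a_i}}{\prod_{j=1}^{r_i}(1-\y^{w_{ij}})},
 \qquad \gamma_i\in\CC,\quad a_i\in\ZZ^d,\quad
 w_{ij}\in\ZZ^d\setminus\{0\},\quad 0\le r_i\le d.
\end{equation}
It is \emph{unimodular} if, for every $i$, we have $\gamma_i=\pm1$ and the
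$w_{ij}$ form a basis of $\ZZ^d$. Let $\Nmin(\cK^v)$ be the least length of a
representation, unimodular or not.

Barvinok \cite{Barvinok,BP} computes a unimodular representation in polynomial
time for fixed $d$. His recursion is also that of Ash and Rudolph \cite{AR}
for modular symbols. It replaces a cone of index $D$ by at most $d$ cones of
index at most $D^{1-1/d}$, and so produces
\[
 O_d\bigl((1+\log D)^{\ln d/\ln(d/(d-1))}\bigr)
\]
terms. This exponent is asymptotic to $d\ln d$. It is the smallest we have
found in the literature; see the survey in \cite{GMPZ}, and \cite{GS} for the
same recursion applied to Dedekind sums. Other algorithms, such as those in
\cite{GMPZ,TXZ}, are polynomial in the subdeterminants themselves, and are
designed for small subdeterminants and large dimension.

Xin and Zhang \cite{XZ} recently found a different polynomial-time algorithm,
based on root averages and Smith normal form. Their main theorem gives
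recursion depth $O_d(1+\log\log(2+D))$ and $(1+\log D)^{O_d(1)}$ unimodular
terms. The exponent obtained from their proof is $\ln d/\ln(d^2/(d^2-1))$,
and they propose sharpening it as a further problem.

We find the optimal exponent. Theorem~\ref{thm:main} shows that
Algorithm~\ref{alg:main} has recursion depth $O_d(1)$ and returns a unimodular
representation whose length satisfies
\[
 \Nout=O_d\bigl((1+\log D)^{d-1}\bigr)
 \qquad\text{and}\qquad
 \Nout=O_d\bigl(\Nmin(\cK^v)\bigr).
\]
It also shows that
\[
 \max_{\ind(\cK^*)\le D}\Nmin(\cK^v)=\Theta_d\bigl((1+\log D)^{d-1}\bigr).
\]
Theorem~\ref{thm:count} counts the lattice points of a polytope given by $m$
inequalities with $L$-bit integer data in
\[
 O_{d,\varepsilon}\bigl(m^{d+1}L^{d-1+\varepsilon}\bigr)
\]
bit operations. These results are unconditional. For counting algorithms that
do not construct a representation, Corollary~\ref{cor:hard} gives two
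reductions, which apply already to denumerants. The first shows that the
problem is $\#\mathrm W[1]$-hard with parameter $d$. The second shows that time
$O(L^{d-1-\varepsilon})$, for a single $d\ge3$ and $0<\varepsilon\le1$, would
solve Max-$k$-SAT on $\nu$ variables in time
$2^{(1-\varepsilon/(d-1))\nu+o(\nu)}$ for every $k$.

The proofs have four ingredients.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item We rescale the coordinates of $\cK^*$ by factors $2^{-t_i}$, where $t$
runs over a $(d-1)$-dimensional grid of side $O_d(1+\log D)$, and label each
$t$ by a shortest lattice vector. The labels satisfy Sperner's boundary
condition. This gives a signed decomposition into cones of bounded index in
one step.
\item We expand an arbitrary representation in a random direction adapted to
$t$. On average, one term can account for only boundedly many of the grid
points at which the rescaled lattice has no very short vector.
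\item For counting, we use a coarser grid recursively and return only a
Taylor polynomial from each subproblem, so that the numbers shrink with the
index.
\item For hardness, we compare a fine and a coarse triangulation of a torus
of algebraic units. The fine one encodes a constraint system, and the coarse
one consists of $(d-1)!$ cones.
\end{enumerate}

Several of the underlying ideas are classical. Shortest vectors along a
diagonal orbit occur in the continued fractions of Minkowski and Voronoi (see
\cite{KU}), and McMullen \cite{McMullen} studied such orbits by a topological
covering argument. Gunnells \cite{Gunnells} reduces modular symbols in rank
one by following a geodesic. The exponent $d-1$ is known to govern the number
of vertices of an integer hull \cite{CHKM,BHL}. The expansions in (ii) are
Lawrence's \cite{Lawrence}, and (iii) is in the spirit of the fast Euclidean
algorithm \cite{Schoenhage}. In (iv) we use the cones of Colmez
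\cite{Colmez,DF}, the cohomological comparison of such cones in \cite{CDG},
and a twist by a character as in \cite{CN}. Nguyen and Pak \cite{NP} earlier
encoded hard problems in continued fractions, for formulas with alternating
quantifiers.

Section~\ref{sec:symbols} sets up the exchange relation, and
Section~\ref{sec:split} proves the shortest-vector split. The algorithm is
assembled in Section~\ref{sec:algorithm}. Section~\ref{sec:lower} contains the
lower bounds, Section~\ref{sec:complexity} the main theorems, and
Section~\ref{sec:hard} the reductions. Section~\ref{sec:conclusion} lists
what remains open.

\section{Simplicial-cone symbols and the exchange relation}\label{sec:symbols}

\subsection{Basic notation and symbols}

We write $\log$ for $\log_2$ and $\norm{\cdot}$ for the maximum norm. Let
$B=(b_1,\dots,b_d)\in\ZZ^{d\times d}$ be nonsingular, let $D=|\det B|$, and
put
\[
 \mathcal C(B,v):=\{x\in\RR^d:\ip{b_j}{x-v}\ge0\text{ for }1\le j\le d\}.
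\]
If the $b_j$ are the primitive generators of $\cK^*$, this cone is $\cK^v$.
Its lattice points depend on $v$ only through $c:=\lceil B^\T v\rceil$. The
integer vectors $w_j:=DB^{-\T}e_j$ generate its edges, and
\begin{equation}\label{eq:box}
 \sigma_{\mathcal C(B,v)}(\y)=
 \frac{\sum_{x\in\Pi}\y^x}{\prod_{j=1}^d(1-\y^{w_j})},
 \qquad
 \Pi:=\{x\in\ZZ^d:c_j\le\ip{b_j}{x}<c_j+D\text{ for all }j\}.
\end{equation}
The set $\Pi$ has $D^{d-1}$ elements. When $D=1$, it is $\{B^{-\T}c\}$.

\begin{definition}
The \emph{symbol} of $B=(b_1,\dots,b_d)$ at $v$ is
\[
 [B]_v=[b_1,\dots,b_d]_v:=\sgn(\det B)\,\sigma_{\mathcal C(B,v)}(\y),
\]
and it is $0$ if $B$ is singular. We put
$\Omega_v:=\{b\in\ZZ^d:\ip bv\notin\ZZ\}$.
\end{definition}

The symbol is alternating in the $b_j$. A small change of the shift puts any
given finite set of nonzero vectors in $\Omega_v$.

\begin{lemma}[Generic shift]\label{lem:shift}
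Let $R\ge1$ be an integer, let $\delta=1/(3RD)$, and put
\[
 v':=B^{-\T}\bigl(c-(\delta,\delta^2,\dots,\delta^d)\bigr).
\]
Then $[B]_{v'}=[B]_v$, and $\Omega_{v'}$ contains every nonzero $b\in\ZZ^d$
with $\norm{B^{-1}b}\le R$.
\end{lemma}

\begin{proof}
The first claim holds because $\lceil B^\T v'\rceil=c$. For the second, the
vector $n=DB^{-1}b$ is integral and nonzero, with $\norm n\le RD$, and
$D\ip b{v'}=\ip nc-\sum_jn_j\delta^j$. Since $RD\delta/(1-\delta)\le1/2$, the
last sum has absolute value at most $1/2$, and its first nonzero term
dominates the remaining terms. So $D\ip b{v'}$ is not an integer.
\end{proof}

\subsection{The exchange relation}

The next identity is the standard cocycle relation for cones; compare
\cite{AR,BP,CDG}. We include a proof to fix the signs and the hypothesis.

\begin{lemma}[Exchange relation]\label{lem:exchange}
If $b_0,\dots,b_d\in\Omega_v$, then
\[
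 \sum_{i=0}^d(-1)^i[b_0,\dots,\widehat{b_i},\dots,b_d]_v=0.
\]
\end{lemma}

\begin{proof}
Identify a function $F$ on $\ZZ^d$ with the series $\sum_xF(x)\y^x$. If $pF$
is a Laurent polynomial for some nonzero Laurent polynomial $p$, call the
rational function $(pF)/p$ the sum of $F$. The sum is independent of $p$ and
linear in $F$. It is zero if $F$ is invariant under a nonzero translation.

Let $H_i$ be the indicator function of $\ip{b_i}{x-v}>0$ on $\ZZ^d$. A product
of fewer than $d$ of the $H_i$ has sum zero. Negating $b_i$ replaces $H_i$ by
$1-H_i$, because $b_i\in\Omega_v$. It therefore changes the sign of both
factors in any nonzero symbol containing $b_i$, and leaves the symbol fixed.

Put $\kappa_i=(-1)^i\det(b_0,\dots,\widehat{b_i},\dots,b_d)$ and
$I=\{i:\kappa_i\ne0\}$. We may assume $I\neq\varnothing$. After negating some
$b_i$, we may also assume that the $\kappa_i$ with $i\in I$ have the same
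sign. Since $\sum_i\kappa_ib_i=0$, we get
$\prod_{i\in I}H_i=\prod_{i\in I}(1-H_i)=0$. Expand
\[
 \prod_{i\in I}(1-H_i)\prod_{j\notin I}H_j=0.
\]
The term with $d+1$ factors vanishes, and the terms with fewer than $d$
factors have sum zero. Hence $\sum_{i\in I}\prod_{j\ne i}H_j$ has sum zero,
which is the assertion.
\end{proof}

\section{The shortest-vector split}\label{sec:split}

\subsection{A triangulated family of norms}

Put $r=d-1$. For a permutation $\pi$ of $\{1,\dots,r\}$ and $0\le j\le r$, let
\[
 o_{\pi,j}:=e_{\pi(1)}+\dots+e_{\pi(j)}\in\ZZ^r.
\]
The simplices with vertices $n+o_{\pi,0},\dots,n+o_{\pi,r}$, for $n\in\ZZ^r$,
form the Freudenthal triangulation of $\RR^r$. Its walls are the hyperplanes
on which a coordinate, or a difference of two coordinates, is an integer. Each
vertex lies in $d!$ simplices.

Fix $B$ and an integer $Q\ge2$. Put $h=\lfloor\log_QD\rfloor+1$, so that
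$Q^h>D$, and let
\[
 \Delta:=\Bigl\{t\in\RR^d:\sum_it_i=0,\ t_i\ge-h\text{ for all }i\Bigr\}.
\]
In the coordinates $s_k=\sum_{i\le k}(t_i+h)$, this simplex is
$0\le s_1\le\dots\le s_r\le dh$. It is therefore a union of $(dh)^{d-1}$
Freudenthal simplices, which we call \emph{cells}. Two vertices $t,t'$ of one
cell lie in $\ZZ^d$ and satisfy $\norm{t-t'}\le1$. Orient $\Delta$ by listing
its corners $dh\,e_j-h\mathbf1$ in the order $j=1,\dots,d$.

For $t\in\Delta\cap\ZZ^d$, define
\[
 G_t:=D^{1/d}\diag(Q^{-t_1},\dots,Q^{-t_d})B^{-1},
 \qquad
 \lambda(t):=\min_{b\in\ZZ^d\setminus\{0\}}\norm{G_tb}.
\]
Since $|\det G_t|=1$, Minkowski's theorem gives $\lambda(t)\le1$. Choose a
vector $\beta(t)$ attaining the minimum and call it the \emph{label} of $t$.
For a cell $S$ with vertices $t^1,\dots,t^d$, listed in positive orientation,
put
\[
 B_S:=\bigl(\beta(t^1),\dots,\beta(t^d)\bigr).
\]

\begin{lemma}\label{lem:labels}
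The labels have the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\norm{B^{-1}\beta(t)}\le1$.
\item If $t_i=-h$, then $\beta(t)$ lies in the span of the $b_j$ with
$j\ne i$.
\item If $t$ is a vertex of the cell $S$, then
$|\det B_S|\le\bigl(\sqrt d\,Q^2\lambda(t)\bigr)^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\beta(t)=B\alpha$, with $\alpha\in D^{-1}\ZZ^d$, and let $t_j\ge0$ be
the largest coordinate of $t$. Comparing $\beta(t)$ with $b_j$ gives
$|\alpha_i|\le Q^{t_i-t_j}$ for every $i$. This proves (i). If $t_i=-h$, then
$|\alpha_i|\le Q^{-h}<1/D$, so $\alpha_i=0$. This proves (ii).

For another vertex $t'$ of $S$, we have
\[
 \norm{G_t\beta(t')}\le Q\norm{G_{t'}\beta(t')}
 \le Q\norm{G_{t'}\beta(t)}\le Q^2\lambda(t).
\]
Hadamard's inequality for $G_tB_S$ now gives (iii).
\end{proof}

\subsection{The exact split}

\begin{proposition}[Shortest-vector split]\label{prop:split}
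If $\Omega_v$ contains $b_1,\dots,b_d$ and all the labels, then
\[
 [B]_v=\sum_{S}[B_S]_v,
\]
where $S$ runs over the $(dh)^{d-1}$ cells.
\end{proposition}

\begin{proof}
Let $V$ be the finite set consisting of the $b_j$ and the labels, and let
$X$ be the full abstract simplex on $V$. The symbol is a linear map on the
oriented chain group $C_{d-1}(X)$. It vanishes on boundaries by
Lemma~\ref{lem:exchange}.

For nonempty $I\subseteq\{1,\dots,d\}$, let $\Delta_I$ be the face of
$\Delta$ spanned by the corners indexed by $I$. Let $X_I$ be the full simplex
on $V\cap\operatorname{span}(b_i:i\in I)$. The assignment
$\Delta_I\mapsto X_I$ is an acyclic carrier.

Consider two augmentation-preserving chain maps $C_*(\Delta)\to C_*(X)$. The
map $f$ sends the $j$th corner to $b_j$. The map $g$ subdivides each face and
then applies the simplicial map $\beta$. Both are carried by
$\Delta_I\mapsto X_I$; for $g$ this is Lemma~\ref{lem:labels}(ii). By the
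acyclic carrier theorem \cite[Theorem~13.3]{Munkres}, there is a chain
homotopy $P$ between them with the same carrier. Thus
\[
 g(\Delta)-f(\Delta)=\partial P(\Delta)+P(\partial\Delta).
\]
The symbol vanishes on the first term on the right. It vanishes on the second
because each simplex in $P(\partial\Delta)$ has all its vertices in one linear
hyperplane. Its values on $f(\Delta)$ and $g(\Delta)$ are the two sides of
the identity.
\end{proof}

\begin{definition}\label{def:thick}
Take $Q=2$ and $0<\rho\le1$. A point $t\in\Delta\cap\ZZ^d$ is
\emph{$\rho$-thick} if $\lambda(t)\ge\rho$. Let $\tau_\rho(B)$ be the number
of $\rho$-thick points, and put $\rho_d:=1/(4\sqrt d)$.
\end{definition}

By Lemma~\ref{lem:labels}(iii), when $Q=2$ every vertex of a cell with
$\det B_S\ne0$ is $\rho_d$-thick. Consequently,
\begin{equation}\label{eq:cells}
 \#\{S:\det B_S\ne0\}\le
 \min\bigl\{d^{d-1}(1+\log D)^{d-1},\ d!\,\tau_{\rho_d}(B)\bigr\},
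 \qquad |\det B_S|\le(4\sqrt d)^d.
\end{equation}

\section{Algorithm}\label{sec:algorithm}

\subsection{Cones of bounded index}

The matrices $B_S$ have bounded determinant, so any unimodular decomposition
finishes the work. We use the step of Ash--Rudolph and Barvinok.

Let $B'$ be an integer matrix with $D'=|\det B'|>1$, and let $\alpha$ be a
shortest nonzero vector of $B'^{-1}\ZZ^d$. This lattice strictly contains
$\ZZ^d$, so $\norm\alpha\le1/2$. Minkowski's theorem gives
$\norm\alpha\le D'^{-1/d}$. Let $B'_j$ be obtained by replacing column $j$ of
$B'$ by $B'\alpha$. If all the columns involved lie in $\Omega_v$, then
Lemma~\ref{lem:exchange} gives
\begin{equation}\label{eq:finish}
 [B']_v=\sum_{j=1}^d[B'_j]_v,
 \qquad |\det B'_j|\le\min\{D'^{\,1-1/d},\,D'/2\}.
\end{equation}

\subsection{The decomposition algorithm}

\begin{algorithm}\label{alg:main}
\leavevmode

\noindent\textbf{Input.} A full-dimensional rational shifted simplicial cone
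$\cK^v\subseteq\RR^d$.

\noindent\textbf{Output.} A unimodular representation of $\sigma_{\cK^v}(\y)$.

\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
\item Let the columns of $B$ be the primitive generators of $\cK^*$, ordered
so that $\det B>0$. Set $Q=2$ and compute $\beta(t)$ for every
$t\in\Delta\cap\ZZ^d$.
\item Form the list of the nonsingular matrices $B_S$.
\item While the list contains a matrix $B'$ with $|\det B'|>1$, replace it by
the nonsingular matrices among $B'_1,\dots,B'_d$ in \eqref{eq:finish}.
\item Let $R\ge1$ be the least integer bounding $\norm{B^{-1}b}$ for all
labels and columns $b$ encountered. Compute the shift $v'$ of
Lemma~\ref{lem:shift}.
\item For each matrix $U$ in the list, output
\[
 \det(U)\,\frac{\y^{U^{-\T}\lceil U^\T v'\rceil}}
 {\prod_{j=1}^d(1-\y^{U^{-\T}e_j})}.
\]
\end{enumerate}
\end{algorithm}

\begin{proposition}[Well-definedness]\label{prop:correct}
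Algorithm~\ref{alg:main} terminates and is correct. The recursion in Step~3
has depth $O(d\log\log(d+2))$, and $R=O_d(1)$.
\end{proposition}

\begin{proof}
By \eqref{eq:cells}, Step~3 starts with $\log D'\le d(2+\frac12\log d)$. The
first bound in \eqref{eq:finish} gives $\log D'\le d$ after
$\lceil d\ln(2+\frac12\log d)\rceil$ levels. The second gives $D'=1$ after at
most $d$ more. The labels satisfy $\norm{B^{-1}b}\le1$, and each level
multiplies this bound by at most $d/2$. Hence $R=O_d(1)$.

By Lemma~\ref{lem:shift}, we have $\sigma_{\cK^v}=[B]_{v'}$, and all vectors
used lie in $\Omega_{v'}$. Proposition~\ref{prop:split} and \eqref{eq:finish}
give $[B]_{v'}=\sum_U[U]_{v'}$. By \eqref{eq:box}, these are the terms of
Step~5.
\end{proof}

\section{Lower bounds for arbitrary representations}\label{sec:lower}

In this section $Q=2$, and the columns of $B$ are the primitive generators of
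$\cK^*$. For $\ip\xi w\ne0$, put $w^\xi:=\sgn\ip\xi w\cdot w$. For a matrix
$W$, define $W^\xi$ column by column.

\subsection{Covering by expanded terms}

Fix a representation \eqref{eq:rep}. Let $\mathcal I$ be the set of indices
$i$ for which $r_i=d$ and $W_i:=(w_{i1},\dots,w_{id})$ is nonsingular. Put
$m_i=|\det W_i|$.

\begin{lemma}\label{lem:cover}
For almost every $(\xi,z)\in\cK^*\times\cK$,
\[
 \sum_{i\in\mathcal I:\ z\in\cone(W_i^\xi)}\frac1{m_i}\ge1.
\]
\end{lemma}

\begin{proof}
Let $\xi$ be interior to $\cK^*$ and orthogonal to no $w_{ij}$. Consider the
ring of formal series in which, for each real $s$, only finitely many
exponents $x$ have $\ip\xi x\le s$. It contains the series of $\cK^v$. The
denominators in \eqref{eq:rep} and \eqref{eq:box} are units of this ring, so
\eqref{eq:rep} holds in it. The inverse of $1-\y^w$ is supported on
$\ZZ_{\ge0}w^\xi$. Therefore
\[
 \cK^v\cap\ZZ^d\subseteq\bigcup_{i=1}^N
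 \Bigl(a_i+\sum_j\ZZ_{\ge0}w_{ij}^\xi\Bigr).
\]

Let $z$ be interior to $\cK$ and on the boundary of no $\cone(W_i^\xi)$ with
$i\in\mathcal I$. Choose a small closed cube $Z$ centered at $z$, interior to
$\cK$ and disjoint from those boundaries. For large $s$, all lattice points of
$sZ$ lie in $\cK^v$. The $i$th set in the union contains a fraction $o(1)$ of
them if $i\notin\mathcal I$ or $z\notin\cone(W_i^\xi)$. Otherwise it contains
a fraction at most $1/m_i+o(1)$, since it lies in a coset of $W_i\ZZ^d$. Let
$s\to\infty$.
\end{proof}

For $t\in\Delta\cap\ZZ^d$, take independent uniform points
$\xi',z'\in(0,1)^d$ and put
\[
 \xi=G_t^{-1}\xi'\in\cK^*,\qquad z=G_t^\T z'\in\cK.
\]
Let $p_t(W)$ be the probability that $z\in\cone(W^\xi)$.

\begin{lemma}\label{lem:prob}
If $W\in\ZZ^{d\times d}$ and $m=|\det W|\ge1$, then
\[
 \sum_{t\ \rho\text{-thick}}p_t(W)=O_d\bigl(\sqrt{m/\rho}\bigr).
\]
\end{lemma}

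\begin{proof}
Let $w_1,\dots,w_d$ be the columns of $W$, and let $w_1^*,\dots,w_d^*$ be the
dual basis. Fix a $\rho$-thick $t$. If $z\in\cone(W^\xi)$, then the products
$\ip\xi{w_j}\ip{w_j^*}z$ are nonnegative, and their sum is
$\ip\xi z=\ip{\xi'}{z'}\le d$. Hence
\begin{equation}\label{eq:product}
 \bigl|\ip{\xi'}{G_t^{-\T}w_j}\bigr|\cdot\bigl|\ip{G_tw_j^*}{z'}\bigr|\le d
 \qquad(1\le j\le d).
\end{equation}
Let $g_t$ be the largest absolute value of an entry of $G_t^{-\T}W$, and take
$j$ to be a column containing such an entry. Since $mw_j^*$ is a nonzero
integer vector, $\norm{G_tw_j^*}\ge\rho/m$.

For $u\ne0$, the event $|\ip{\xi'}u|\le\theta\norm u$ has probability at most
$2\theta$, as one sees by conditioning on all but one coordinate. The same
holds for $z'$. With $\theta=(dm/(\rho g_t))^{1/2}$, inequality
\eqref{eq:product} forces one of the two corresponding events. Thus
\begin{equation}\label{eq:pt}
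 p_t(W)\le4\bigl(dm/(\rho g_t)\bigr)^{1/2}.
\end{equation}

It remains to bound $g_t$ from below. Let $2^{\mu_i}$ be the maximum norm of
row $i$ of $G_0^{-\T}W$, and let $\bar\mu$ be the mean of the $\mu_i$.
Hadamard's inequality gives $2^{\bar\mu}\ge d^{-1/2}$. Put
$t^0=\bar\mu\mathbf1-\mu$. The coordinates of $t-t^0$ sum to zero, so
\[
 g_t=\max_i2^{t_i+\mu_i}=2^{\bar\mu}\max_i2^{t_i-t_i^0}
 \ge d^{-1/2}\,2^{\norm{t-t^0}/d}.
\]
Substitute this in \eqref{eq:pt}. The sum of $2^{-\norm{t-t^0}/(2d)}$ over
$t\in\ZZ^d$ is $O_d(1)$, uniformly in $t^0$.
\end{proof}

\begin{theorem}\label{thm:lower}
There is $c_d>0$ such that, for every $\cK^v$ and every $0<\rho\le1$,
\[
 \Nmin(\cK^v)\ge c_d\sqrt\rho\;\tau_\rho(B).
\]
\end{theorem}

\begin{proof}
Taking expectations in Lemma~\ref{lem:cover} gives
$1\le\sum_{i\in\mathcal I}p_t(W_i)/m_i$ for every $t$. Sum over the
$\rho$-thick points and apply Lemma~\ref{lem:prob}. This gives
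$\tau_\rho(B)=O_d\bigl(\sum_{i\in\mathcal I}(\rho m_i)^{-1/2}\bigr)
=O_d(N\rho^{-1/2})$.
\end{proof}

\subsection{Cones with many thick points}

For a prime $p$ and $a\in\{1,\dots,p-1\}^{d-1}$, let
\[
 B_a:=\Bigl(e_1,\dots,e_{d-1},\ pe_d-\sum_{i<d}a_ie_i\Bigr).
\]
Its columns are primitive and its determinant is $p$.

\begin{proposition}\label{prop:generic}
Let $0<\rho\le1$. For all but a fraction at most $(4\rho)^d$ of the vectors
$a$,
\[
 \tau_\rho(B_a)\ge\tfrac12\bigl(d^{-2}\log p\bigr)^{d-1}.
\]
\end{proposition}

\begin{proof}
Consider the points $t\in\ZZ^d$ with $\sum t_i=0$ and
$\norm t\le(\log p)/d$. They lie in $\Delta$. There are at least
$(d^{-2}\log p)^{d-1}$ of them, since we may choose $t_1,\dots,t_{d-1}$ freely
with $|t_i|\le d^{-2}\log p$.

The lattice $pB_a^{-1}\ZZ^d$ consists of the $n\in\ZZ^d$ with
$n_i\equiv a_in_d\pmod p$ for $i<d$. If $\lambda(t)<\rho$, it contains a
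nonzero $n$ with
\[
 |n_i|<\rho\,2^{t_i}p^{1-1/d}\le p\qquad(1\le i\le d).
\]
The congruences then force all $n_i$ to be nonzero. There are at most
$(2\rho)^dp^{d-1}$ such candidates $n$, and each satisfies the congruences for
a fraction $(p-1)^{1-d}\le(2/p)^{d-1}$ of the $a$. So $t$ fails to be
$\rho$-thick for a fraction at most $(4\rho)^d/2$ of the $a$. Markov's
inequality completes the proof.
\end{proof}

\section{Complexity}\label{sec:complexity}

In the running times below, $d$ is fixed. Arithmetic and extended gcds on
$L$-bit integers take $L^{1+o(1)}$ bit operations \cite{Schoenhage}. Hence so
does a Hermite normal form, which needs $O_d(1)$ such operations. Eisenbrand
and Rote \cite{ER} show that lattice basis reduction and shortest vector
computation in fixed dimension take $O(\mathsf M(L)\log^{d-1}L)$ bit
operations, where $\mathsf M$ is the cost of multiplication. A vector that is
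shortest in the maximum norm has coefficients $O_d(1)$ in a reduced basis, so
it too can be found in $L^{1+o(1)}$ bit operations.

\subsection{The length of the decomposition}

\begin{theorem}[Complexity and optimality of Algorithm~\ref{alg:main}]
\label{thm:main}
Let $\cK^v\subseteq\RR^d$ be a full-dimensional rational shifted simplicial
cone, given with $L$-bit data, and let $D=\ind(\cK^*)$.
Algorithm~\ref{alg:main} returns a unimodular representation of
$\sigma_{\cK^v}$. Its recursion depth is $O_d(1)$, and its bit complexity is
$(1+\log D)^{d-1}L^{1+o(1)}$. Its length $\Nout$ satisfies
\begin{equation}\label{eq:upper}
 \Nout\le d^{O(d\log\log(d+2))}\,(1+\log D)^{d-1}
\end{equation}
and
\begin{equation}\label{eq:instance}
 \Nmin(\cK^v)\le\Nout=O_d\bigl(\Nmin(\cK^v)\bigr).
\end{equation}
Conversely, for every $D\ge1$ there is a cone $\cK$ with $\ind(\cK^*)\le D$
such that $\Nmin(\cK^v)=\Omega_d((1+\log D)^{d-1})$ for every shift $v$.
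\end{theorem}

\begin{proof}
Correctness and the depth bound are Proposition~\ref{prop:correct}. By that
proposition, each nonsingular $B_S$ gives at most $d^{O(d\log\log(d+2))}$
terms. The first estimate in \eqref{eq:cells} therefore gives
\eqref{eq:upper}. The second gives $\Nout=O_d(\tau_{\rho_d}(B))$, and
Theorem~\ref{thm:lower} then yields \eqref{eq:instance}.

The label $\beta(t)$ comes from a shortest vector of the lattice generated by
the integer matrix $D\,2^{dh}\diag(2^{-t_i})B^{-1}$. Since $2^h\le2D$, its
entries have $O_d(L)$ bits. The same is true of all numbers in Steps~2--5,
because $R=O_d(1)$. Each vertex and each cell thus costs $L^{1+o(1)}$ bit
operations.

For the converse we may assume $D\ge2$. Choose a prime $p$ with $D/2<p\le D$,
and apply Proposition~\ref{prop:generic} and Theorem~\ref{thm:lower} with
$\rho=1/8$.
\end{proof}

\begin{remark}[Comparison with the earlier algorithms]
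For $d=2$, the bound \eqref{eq:upper} has the order given by continued
fractions. For $d=3$ and $d=4$, the exponents are $2$ and $3$, against about
$2.71$ and $4.82$ in Barvinok's bound. Proposition~\ref{prop:generic} shows
that the order $(\log p)^{d-1}$ is needed for most of the cones dual to
$\cone(B_a)$. Step~3 may be replaced by the algorithm of \cite{XZ}; this
changes only the factor depending on $d$, and avoids Barvinok's recursion
altogether. Finally, Steps~1--3 do not depend on the shift. For a Laurent
polynomial numerator in the constant-term model of \cite{XZ}, where each
monomial corresponds to a shift, they need to be run only once.
\end{remark}

\subsection{Counting}

Evaluating the output of Algorithm~\ref{alg:main} term by term costs
$L^{d+o(1)}$ bit operations. We save a further factor of almost $L$ by
applying the split recursively with a large $Q$.

For $B,c,w_j,\Pi$ as in \eqref{eq:box}, define the power series
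\begin{equation}\label{eq:jet}
 E_{B,c}(z):=\sigma_{\mathcal C(B,v)}(e^z)\prod_{j=1}^d\ip{w_j}z
 =\sum_{x\in\Pi}e^{\ip xz}\prod_{j=1}^d\frac{\ip{w_j}z}{1-e^{\ip{w_j}z}}.
\end{equation}
Its \emph{jet} is its Taylor polynomial of total degree at most $d$. If $B$
and $c$ have $L$-bit entries, the right-hand side shows that the jet consists
of $O_d(1)$ rational numbers of $O_d(L)$ bits.

\begin{proposition}\label{prop:jet}
For every $\varepsilon>0$, the jet of $E_{B,c}$ can be computed in
$O_{d,\varepsilon}(L^{d-1+\varepsilon})$ bit operations.
\end{proposition}

\begin{proof}
Call $(B,c)$ \emph{reduced} if all its entries lie in $[0,D]$. Write $B=UB'$
with $U\in\operatorname{GL}_d(\ZZ)$ and $B'$ in Hermite normal form. Since
$D\ZZ^d\subseteq B'^\T\ZZ^d$, we can write $c=c'+B'^\T x_0$ with
$x_0\in\ZZ^d$ and $c'\in[0,D)^d$. Then $(B',c')$ is reduced, and the
substitution $x'=U^\T x-x_0$ gives
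\[
 E_{B,c}(z)=e^{\ip{x_0}{U^{-1}z}}E_{B',c'}(U^{-1}z).
\]
So the problem passes to a reduced pair at a cost of $L^{1+o(1)}$.

Let $T(\ell)$ be the cost for reduced pairs with $D\le2^\ell$. Fix an integer
$k$ so large that
\begin{equation}\label{eq:k}
 (2dk)^{d-1}(3d/k)^{d-1+\varepsilon}\le\tfrac12.
\end{equation}
If $\ell<k(2+\frac12\log d)$, use \eqref{eq:jet} directly. Otherwise apply
Proposition~\ref{prop:split} with $Q=2^{\lceil\ell/k\rceil}$ and with the shift
$v'$ of Lemma~\ref{lem:shift} for $R=1$. Now $h\le2k$, so there are at most
$(2dk)^{d-1}$ cells. By Lemma~\ref{lem:labels}(iii), each nonsingular $B_S$
has
\[
 \log|\det B_S|\le d\bigl(\tfrac12\log d+2\ell/k+2\bigr)\le3d\ell/k.
\]
Reduce each pair $(B_S,\lceil B_S^\T v'\rceil)$ and compute its jet
recursively.

Let $E_S$ be the series \eqref{eq:jet} for this pair, and let $p_S$ be its
product of $d$ linear forms. Let $p$ be the product belonging to $B$. With all
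indices running over the nonsingular cells, the split gives
\[
 E_{B,c}\prod_Sp_S=p\sum_S\pm E_S\prod_{S'\ne S}p_{S'}.
\]
The polynomials $p$ and $p_S$ are homogeneous of the same degree. Hence each
homogeneous component of $E_{B,c}$ is obtained from the components of the same
degree in the $E_S$ by an exact polynomial division. This takes $O_{d,k}(1)$
arithmetic operations on numbers of $O_{d,k}(\ell)$ bits. Therefore
\[
 T(\ell)\le(2dk)^{d-1}\,T(3d\ell/k)+O_{d,\varepsilon}(\ell^{1+\varepsilon}).
\]
By \eqref{eq:k} and induction,
$T(\ell)=O_{d,\varepsilon}(\ell^{d-1+\varepsilon})$.
\end{proof}

\begin{theorem}\label{thm:count}
Fix $d\ge2$ and $\varepsilon>0$. Let $\cP=\{x\in\RR^d:Ax\ge c\}$ be bounded,
where $A\in\ZZ^{m\times d}$ and $c\in\ZZ^m$ have $L$-bit entries. Then
$\#(\cP\cap\ZZ^d)$ can be computed deterministically in
$O_{d,\varepsilon}(m^{d+1}L^{d-1+\varepsilon})$ bit operations. In particular,
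a denumerant with $d+1$ parts can be computed in
$O_{d,\varepsilon}(L^{d-1+\varepsilon})$ bit operations.
\end{theorem}

\begin{proof}
Replace $c_i$ by $c_i-\delta^i$ for sufficiently small $\delta>0$. The lattice
points do not change, and the polytope becomes simple or is empty. Treating
$\delta$ symbolically, find its vertices by testing each set of $d$ rows
against the other inequalities. This costs $m^{d+1}L^{1+o(1)}$ bit operations.
The tangent cone at the vertex with row set $J$ has the lattice points of
$A_Jx\ge c_J$. By Brion's theorem, $\sigma_\cP$ is the sum of the generating
functions of these cones.

Take $\xi=(1,u,\dots,u^{d-1})$, where the integer $u=2^{O_d(L)}$ exceeds twice
the norm of every edge vector $w_j$ that occurs. Then no $\ip{w_j}\xi$
vanishes. The count is $\CT_s\sigma_\cP(e^{s\xi})$. Each cone contributes the
coefficient of $s^d$ in $E_{A_J^\T,c_J}(s\xi)$, divided by
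$\prod_j\ip{w_j}\xi$. Compute these numbers by Proposition~\ref{prop:jet},
approximate each within $1/(4m^d)$, add, and round.

For a denumerant, a Hermite normal form either shows that the equation has no
integer solution or parametrizes its integer solutions by $\ZZ^d$. In the
second case apply the first part with $m=d+1$.
\end{proof}

\section{Hardness of computing denumerants}\label{sec:hard}

Theorem~\ref{thm:lower} limits only algorithms that construct a
representation. We now give a reduction that applies to every counting
algorithm. As before, $r=d-1$. For positive integers $N_1,\dots,N_r$, put
$\Gamma=N_1\ZZ\times\dots\times N_r\ZZ$. If $a_1,\dots,a_r$ are units modulo
$M$ and $n\in\ZZ^r$, then $a^n$ denotes any integer representing
$\prod_ia_i^{n_i}$ modulo $M$.

\subsection{From simplices to denumerants}

The following lemma uses the idea of Paz and Schnorr \cite{PS} of
approximating a lattice by one with a cyclic quotient.

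\begin{lemma}\label{lem:denumerant}
Let $\{x\in\RR^d:Ax\ge c\}$ be a $d$-dimensional simplex given by $d+1$
inequalities with $L$-bit integer data. In $L^{1+o(1)}$ bit operations, one can
find a denumerant with $d+1$ parts and $O_d(L)$-bit data that equals its number
of lattice points.
\end{lemma}

\begin{proof}
Index the rows by $0,\dots,d$ and the columns by $1,\dots,d$. After unimodular
column operations, rows $0,\dots,d-1$ form a lower triangular matrix, with
determinant $D_0\ne0$. By Cramer's rule there is $\varrho=2^{O_d(L)}$ such that
$Ax\ge c-s\mathbf1$ with $s\ge0$ implies $\norm x\le\varrho(1+s)$. Choose a
multiple $K=2^{O_d(L)}$ of $2D_0$ with $K>6\varrho$. Let $J$ be the identity
matrix with a zero row placed on top, and put
\[
 A'=KA+J,\qquad c'=Kc-\tfrac K2\mathbf1.
\]
If $A'x\ge c'$, then $\norm x\le\varrho(\frac32+\norm x/K)$, so
$\norm x\le3\varrho$. Thus $\norm{Jx}<K/2$ on both polyhedra. It follows that
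the new one contains the old one and has the same lattice points.

The minor of $A'$ without row $d$ is $K^dD_0$, and the minor without row $0$
is $1$ modulo $K$. These are coprime, so $A'\ZZ^d=\ZZ^{d+1}\cap a^\perp$ for a
primitive integer vector $a$. Since the new polyhedron is nonempty and bounded,
we may take $a$ strictly positive. Then $x\mapsto X=A'x-c'$ is a bijection from
the lattice points onto the nonnegative integer solutions of
$\ip aX=-\ip a{c'}$.
\end{proof}

\subsection{A sum over a torus of units}

\begin{proposition}\label{prop:torus}
Let $M$ be odd and positive, let $N_i\equiv1\pmod d$, and let
$0\le\alpha,a_1,\dots,a_r<M$ be integers with $a_i^{N_i}\equiv1\pmod M$.
Suppose that $2\alpha a^n/M\notin\ZZ$ for all $n\in\ZZ^r$. Put
\[
 \mathsf s(n):=(-1)^{\lceil2\alpha a^n/M\rceil},
 \qquad
 \Theta:=\sum_{n\in\ZZ^r/\Gamma}\ \sum_\pi\sgn(\pi)
 \prod_{j=0}^r\mathsf s(n+o_{\pi,j}),
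\]
and let $L=\max_iN_i\cdot\log M$. Then $\Theta$ can be computed from $2^dr!$
denumerants with $d+1$ parts and $O_d(L)$-bit data, using $L^{1+o(1)}$ further
bit operations.
\end{proposition}

\begin{proof}
\emph{The units.} Choose $a_d$ with $a_1\cdots a_d+(-1)^d\equiv0\pmod M$.
Replace each $a_i$ by the odd representative of its class modulo $M$ in
$[4iM,4iM+2M)$. Following the construction of units in \cite{ABC}, put
\[
 f(\theta)=\prod_{i=1}^d(\theta+a_i)+(-1)^d,
 \qquad \cO=\ZZ[\theta]/(f),\qquad \eta_i=\theta+a_i.
\]
Identify $\cO$ with $\ZZ^d$ by the basis $1,\theta,\dots,\theta^r$.
Multiplication by $\eta_i$ has determinant $(-1)^df(-a_i)=1$. So
$\eta^n:=\prod_{i\le r}\eta_i^{n_i}$ is defined for all $n\in\ZZ^r$.

The polynomial $f$ is irreducible, by Schur's classical argument. Indeed, a
monic integer factor takes values $\pm1$ at the $d$ points $-a_i$. These values
are equal, because the $a_i$ differ by more than $2$. A factor of degree less
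than $d$ is therefore constant.

Let $\omega\in\CC$ be a root of $f$, and let
$\xi=f(\theta)/(\theta-\omega)\in\cO\otimes\CC$. This is an eigenvector for
multiplication by every element of $\cO$. Its coordinates are monic integer
polynomials in $\omega$ of degrees $r,\dots,0$. Hence $\ip\xi w\ne0$ for all
nonzero $w\in\ZZ^d$.

Modulo $2$, every $\eta_i$ equals $\bar\eta=1+\theta$, and $\bar\eta^d=1$. The
elements $1,\bar\eta,\dots,\bar\eta^r$ form a basis of $\cO/2\cO$. Let
$u\in\cO$ represent their sum, and put $\chi(x)=(-1)^{\ip ux}$. Then
$\eta^nu\equiv u\pmod2$ for all $n$.

Finally, put $v=(2\alpha/M)e_1$. Since $M\mid f(0)$, taking the constant
coefficient modulo $M$ is a ring homomorphism $\cO\to\ZZ/M\ZZ$. Thus
\begin{equation}\label{eq:pairing}
 \ip{\eta^nb}v\equiv a^n\ip bv\pmod{2\ZZ}\qquad(b\in\cO).
\end{equation}
In particular, $\eta^n\in\Omega_v$ and
$(-1)^{\lceil\ip{\eta^n}v\rceil}=\mathsf s(n)$.

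\smallskip
\emph{An invariant cocycle.} The substitution
$\y^x\mapsto\chi(x)e^{s\ip\xi x}$ sends no binomial $1-\y^w$ with $w\ne0$ to
zero. It therefore maps each symbol to a Laurent series in $s$. For
$n^0,\dots,n^r\in\ZZ^r$, define
\[
 \psi(n^0,\dots,n^r):=\CT_s\ e^{-s\ip\xi v}\,
 [\eta^{n^0},\dots,\eta^{n^r}]_v\Big|_{\y^x\mapsto\chi(x)e^{s\ip\xi x}}.
\]
Let $C_*$ be the chain complex of ordered tuples of points of $\ZZ^r$. By
Lemma~\ref{lem:exchange}, $\psi$ vanishes on boundaries.

We claim that $\psi$ is invariant under translation by $n\in\Gamma$. Let $g$
be the matrix of multiplication by $\eta^n$. By \eqref{eq:pairing},
$g^\T v-v\in2\ZZ^d$. Hence $x\mapsto g^\T(x-v)+v$ is a bijection of $\ZZ^d$.
It preserves $\chi$, it carries $\mathcal C(gB,v)$ onto $\mathcal C(B,v)$, and
it multiplies $\ip\xi{x-v}$ by the nonzero eigenvalue of $g$ on $\xi$. Also
$\det g=1$. By \eqref{eq:box}, the two Laurent series differ only by a
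rescaling of $s$, so they have the same constant term. This proves the claim.

\smallskip
\emph{Two fundamental cycles.} Put $\mathbf N=\diag(N_1,\dots,N_r)$. In the
coinvariant complex $(C_*)_\Gamma$, consider
\[
 \sum_{n\in\ZZ^r/\Gamma}\sum_\pi\sgn(\pi)\,(n+o_{\pi,0},\dots,n+o_{\pi,r})
 \quad\text{and}\quad
 \sum_\pi\sgn(\pi)\,(\mathbf No_{\pi,0},\dots,\mathbf No_{\pi,r}).
\]
These are the oriented cycles of the fine and the coarse Freudenthal
subdivisions of the torus $\RR^r/\Gamma$. Sending a tuple to its affine simplex
maps $C_*$ to the singular complex of $\RR^r$. Both complexes are free
resolutions of $\ZZ$ over $\ZZ[\Gamma]$, so this map induces an isomorphism
$H_r((C_*)_\Gamma)\cong H_r(\RR^r/\Gamma)$. Both cycles go to the fundamental
class. Hence $\psi$ has the same value on them.

\smallskip
\emph{Evaluation.} In each tuple of either cycle, the coordinate sums of the
$d$ points run through all residues modulo $d$. The columns $b_j$ of the
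associated matrix $B$ therefore reduce modulo $2$ to
$1,\bar\eta,\dots,\bar\eta^r$ in some order. So $D=|\det B|$ is odd,
$\sum_jb_j\equiv u\pmod2$, and $\chi(w_j)=(-1)^D=-1$ for every $j$. By
\eqref{eq:box}, the value of $\psi$ on the tuple is
\begin{equation}\label{eq:value}
 2^{-d}\sgn(\det B)\sum_{x\in\Pi}\chi(x).
\end{equation}
For a fine tuple, the columns of $B$ are $\eta^n$ times monic polynomials of
degrees $0,\dots,r$, so $\det B=1$. The single point $x\in\Pi$ satisfies
$\ip{b_j}x=\lceil\ip{b_j}v\rceil$, and hence
$\chi(x)=\prod_j\mathsf s(n+o_{\pi,j})$. The value of $\psi$ on the fine cycle
is therefore $2^{-d}\Theta$.

It remains to evaluate \eqref{eq:value} on the $r!$ coarse tuples. Their
matrices have $O_d(L)$-bit entries and are found by repeated squaring in
$L^{1+o(1)}$ bit operations. Let $\Lambda=\ker\chi$, a sublattice of index $2$.
Then $\sum_{x\in\Pi}\chi(x)=2\,\#(\Pi\cap\Lambda)-D^{d-1}$. Writing
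$X_j=\ip{b_j}x-c_j$, inclusion--exclusion gives
\[
 \#(\Pi\cap\Lambda)=\sum_{J\subseteq\{1,\dots,d\}}(-1)^{|J|}\,
 \#\Bigl\{x\in\Lambda:X_j\ge D\cdot1_{j\in J}\text{ for all }j,\
 \sum_jX_j\le dD+1\Bigr\}.
\]
In a basis of $\Lambda$, each summand counts the lattice points of a simplex.
Apply Lemma~\ref{lem:denumerant}.
\end{proof}

\subsection{Encoding a constraint system}

\begin{lemma}\label{lem:encode}
Let $E$ be a positive integer and let
$\phi_1,\dots,\phi_m:\ZZ^r\to E^{-1}\ZZ/\ZZ$ be given by tables. Suppose that
$\phi_l$ has a period $P_{l,i}\mid N_i$ in coordinate $i$, and that
$P_{l,1},\dots,P_{l,r}$ are pairwise coprime with product $P_l\le P$. In time
$O_d((2mPE)^{O(1)})$, one can compute an odd $M$ and integers
$\alpha,a_1,\dots,a_r$ such that $a_i^{N_i}\equiv1\pmod M$ and
\[
 \frac{\alpha a^n}M-\sum_{l=1}^m\phi_l(n)\in\Bigl[0,\frac1E\Bigr)+\ZZ
 \qquad(n\in\ZZ^r).
\]
\end{lemma}

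\begin{proof}
Put $\ell_l(n)=\sum_in_iP_l/P_{l,i}$. By the Chinese remainder theorem,
$\phi_l(n)\equiv g_l(\ell_l(n))$ for a function
$g_l:\ZZ\to[0,1)\cap E^{-1}\ZZ$ of period $P_l$. Set
\[
 X=2mE\prod_{1\le l<l'\le m}\bigl(l'^{\,P_lP_{l'}}-l^{P_lP_{l'}}\bigr),
 \qquad X_l=lX,\qquad M_l=X_l^{P_l}-1.
\]
The $M_l$ are odd and coprime to $X$. A prime dividing both $M_l$ and $M_{l'}$
would divide $X_{l'}^{P_lP_{l'}}-X_l^{P_lP_{l'}}$, and hence $X$. So the $M_l$
are pairwise coprime.

Since $E\mid X_l$, the number $\alpha_l:=M_l\sum_{j\ge0}g_l(j)X_l^{-j}
=\sum_{j=0}^{P_l-1}g_l(j)X_l^{P_l-j}$ is an integer. For $j\ge0$,
\[
 \frac{\alpha_lX_l^j}{M_l}\equiv g_l(j)+\sum_{j'\ge1}g_l(j+j')X_l^{-j'}
 \pmod\ZZ,
\]
and the last sum lies in $[0,1/(mE))$. Let $M=\prod_lM_l$ and
$\alpha=\sum_l\alpha_lM/M_l$. Choose $a_i\equiv X_l^{P_l/P_{l,i}}\pmod{M_l}$
for all $l$. Then $a^n\equiv X_l^{\ell_l(n)}\pmod{M_l}$, and both assertions
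follow. All these numbers have $(2mPE)^{O(1)}$ bits.
\end{proof}

A \emph{constraint system} has $\mu$ variables with values in
$\{0,\dots,A-1\}$ and $m\ge1$ constraints. Each constraint involves at most
$k$ variables, where $k\ge1$, and is given by a table. For an integer
$0\le\vartheta\le m$, let $Z_\vartheta$ be the number of assignments violating
at most $\vartheta$ constraints.

\begin{theorem}\label{thm:reduction}
Let $d\ge2$. For every constraint system there are
\[
 q=O_d\bigl(A+\mu\log(\mu+1)\bigr)
 \qquad\text{and}\qquad
 L=O_d\bigl(q^{\lceil\mu/(d-1)\rceil}(mq^k)^{O(1)}\bigr)
\]
such that $Z_\vartheta$ can be computed from $4^d(d-1)!$ denumerants with $d+1$
parts and $L$-bit data, using $O_d(L^{1+o(1)})$ further bit operations. The
exponent $O(1)$ is absolute, and the reduction is uniform in $d$.
\end{theorem}

\begin{proof}
Let $p_1<\dots<p_r$ be the first $r$ primes exceeding $d$. Let
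$q_1<\dots<q_\mu=q$ be the first $\mu$ primes exceeding $\max(A,p_r)$.
Chebyshev's estimates give the bound on $q$. Divide the variables into $r$
groups of size at most $\lceil\mu/r\rceil$, and let $i(l)$ be the group of
variable $l$. Put
\[
 N_i=\kappa_ip_i\prod_{l:\,i(l)=i}q_l,
\]
where $1\le\kappa_i<d$ is chosen so that $N_i\equiv1\pmod d$.

Say that $n\in\ZZ^r$ has \emph{type} $j$, for $0\le j\le r$, if
$n_i\equiv(o_{\mathrm{id},j})_i\pmod{p_i}$ for every $i$. A point of type $0$
determines values $z_l=n_{i(l)}\bmod q_l$. Each tuple
$(z_l)\in\prod_l\{0,\dots,q_l-1\}$ comes from exactly $\kappa=\prod_i\kappa_i$
classes of type $0$ modulo $\Gamma$. For $n$ of type $0$, put
\[
 V(n)=\#\{\text{constraints not satisfied by }z\}+(m+1)\,\#\{l:z_l\ge A\},
\]
where a constraint with an argument out of range is not satisfied. For all
other $n$, put $V(n)=0$. Let $F(n)=1$ if $V(n)\le\vartheta$, and $F(n)=-1$
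otherwise.

For $\varsigma=(\varsigma_0,\dots,\varsigma_r)\in\{\pm1\}^d$, put
$\varsigma(n)=\varsigma_j$ if $n$ has type $j$, and $\varsigma(n)=1$ if $n$ has
no type. With $E=4(m+1)(\mu+1)$, define
\[
 \phi_\varsigma(n)=\frac{2V(n)-2\vartheta-1}E+\frac{1-\varsigma(n)}4.
\]
This is a sum of $m+\mu+1$ functions of the kind allowed in
Lemma~\ref{lem:encode}, with $P=p_1\cdots p_rq^k$. There is one for each
constraint, one for the range of each variable, and one for the remaining
terms. Apply that lemma, and reduce $\alpha$ and the $a_i$ modulo $M$.

After an error in $[0,1/E)$ is added, the first summand of
$\phi_\varsigma(n)$ lies in $(-\frac12,0)$ if $F(n)=1$, and in $(0,\frac12)$
if $F(n)=-1$. So Proposition~\ref{prop:torus} applies, with
$\mathsf s(n)=\varsigma(n)F(n)$. Denote the resulting sum by
$\Theta_\varsigma$.

In $\sum_\varsigma\varsigma_0\cdots\varsigma_r\Theta_\varsigma$, a pair
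$(n,\pi)$ contributes only if its $d$ vertices have all $d$ types. In that case
$\{n_i,n_i+1\}=\{0,1\}$ modulo $p_i\ge3$ for every $i$. Thus $n$ has type $0$
and $\pi$ is the identity. Since $F=1$ at the other vertices,
\[
 2^{-d}\sum_\varsigma\varsigma_0\cdots\varsigma_r\,\Theta_\varsigma
 =\sum_{\substack{n\in\ZZ^r/\Gamma\\ n\text{ of type }0}}F(n)
 =\kappa\,(2Z_\vartheta-q_1\cdots q_\mu).
\]
This determines $Z_\vartheta$. The bounds follow from
$N_i=O_d(q^{\lceil\mu/r\rceil})$, $\mu\le q$, and
$\log M=O_d((mq^k)^{O(1)})$.
\end{proof}

\begin{corollary}\label{cor:hard}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Computing denumerants is $\#\mathrm W[1]$-hard under parameterized Turing
reductions, with the number of parts as parameter. In particular, the lattice
points of a $d$-simplex cannot be counted in time $f(d)L^{O(1)}$, with $f$
computable, unless $\mathrm W[1]=\mathrm{FPT}$.
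\item Suppose that, for some $d\ge3$ and $0<\varepsilon\le1$, denumerants with
$d+1$ parts can be computed in time $O(L^{d-1-\varepsilon})$. Then
Max-$k$-SAT with $\nu$ variables, $k=o(\nu/\log\nu)$, and $2^{o(\nu)}$ clauses
can be solved in time $2^{(1-\varepsilon/(d-1))\nu+o(\nu)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Counting $r$-cliques is $\#\mathrm W[1]$-complete \cite{FG}. For a graph
with $A$ vertices and $r\ge2$, take $d=r+1$ and $\mu=r$, and require every pair
of variables to be adjacent. Then $Z_0$ is $r!$ times the number of
$r$-cliques, and $L=O_d(A^{O(1)})$.

(ii) Group the Boolean variables into blocks of $\lceil\log\nu\rceil$, and
regard each block as one variable. Then $A<2\nu$,
$\mu=\lceil\nu/\lceil\log\nu\rceil\rceil$, and $q=O_d(\nu)$. Hence
$L\le2^{\nu/(d-1)+o(\nu)}$. Find the least $\vartheta$ with $Z_\vartheta>0$ by
binary search. Since $d-1-\varepsilon\ge1$, the reduction also fits within the
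stated time.
\end{proof}

\begin{remark}
A refutation of the Exponential Time Hypothesis has been announced
\cite{ETH}. We use neither that hypothesis nor its strong form. Part (ii) is an
unconditional implication between two algorithmic statements. It concerns
optimization over dense instances, and the saving is independent of $k$.
\end{remark}

\section{Concluding remarks}\label{sec:conclusion}

Up to a factor depending on $d$, the shortest representation of a shifted
simplicial cone has length $\tau_{\rho_d}(B)$, the number of thick points on
the diagonal orbit of its lattice. Algorithm~\ref{alg:main} attains this
length with unimodular terms. The worst-case order is $(1+\log D)^{d-1}$, and
the same exponent, up to $\varepsilon$, bounds the bit complexity of counting.

Three questions remain. First, Theorem~\ref{thm:lower} allows at most $d$
binomials in each denominator, as in the outputs of \cite{Barvinok,XZ}. We do
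not know whether it extends to a larger bounded number, as allowed in
\cite{BW}. Second, our evidence that the running time in
Theorem~\ref{thm:count} is optimal is the reduction in
Corollary~\ref{cor:hard}; we prove no unconditional lower bound on the time
needed for counting. Third, we have not optimized the factor depending on $d$
in \eqref{eq:upper}, and we make no claim about practical performance.

\end{document}
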